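\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Zp}{\mathbf Z_p}
\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\Fp}{\mathbf F_p}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\PaB}{\mathbf{PaB}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}

\title[GT-action and deformation quantization at a prime]{GT-action and deformation quantization in mixed and positive characteristic}
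\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a version of Kontsevich's formality theorem over the $p$-adic integers. For $p\geq5$ it classifies the noncommutative liftings of affine space from $\Fp$ to $\Zp$ by Poisson brackets. In characteristic $p$ it shows that every Poisson bracket on affine space can be quantized modulo $\hbar^{p+1}$, and that some cannot be quantized modulo $\hbar^{p+2}$. The proof carries a Grothendieck--Teichm\"uller symmetry from the little disk operad over to the Hochschild complex.
\end{abstract}

\maketitle

\section*{Introduction}

Kontsevich \cite{K03} proved that in characteristic zero the Hochschild complex of a polynomial ring is formal as a dg Lie algebra. Hence formal noncommutative deformations of affine space are classified by formal Poisson brackets, and every Poisson bracket can be quantized. Tamarkin \cite{Ta} derived this theorem from the formality of the little disk operad.

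Much less is known at a prime $p$. Bezrukavnikov and Kaledin \cite{BK} studied the quantization of symplectic varieties in characteristic $p$ which carry a restricted structure. Petersen \cite{Pe} deduced the formality of little disks from the action of the Grothendieck--Teichm\"uller group $GT$, and this argument gives formality over $\Fp$ in a range of degrees \cite{CH,BH}. Boavida de Brito and Horel \cite{BH} expressed the hope that this would lead to a version of Kontsevich's theorem in positive characteristic.

Here we prove such a version, over $\Zp$ and for every $p$. Theorem~\ref{A} gives a minimal model of the Hochschild complex in which associativity becomes an equation for a bivector field $\pi$ of the form
\[ J(\pi)+Q_{p+1}(\pi)+Q_{2p}(\pi)+Q_{3p-1}(\pi)+\dots=0. \]
Here $J(\pi)=0$ is the Jacobi identity and $Q_n$ is homogeneous of degree $n$. After inverting $p$, the higher terms are removed by a change of variables which converges on an explicit $p$-adic disk.

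There are two consequences. First, in characteristic $p$ every Poisson bracket on affine space can be quantized modulo $\hbar^{p+1}$. This is sharp for every $p$, already in four variables (Theorem~\ref{B}). Second, Kontsevich's classification holds in full with $p$ itself as Planck's constant. For $p\geq5$, the complete flat associative $\Zp$-algebras lifting $\Fp[x_1,\dots,x_d]$ correspond, up to isomorphism, to the Poisson brackets on the $p$-adic completion of $\Zp[x_1,\dots,x_d]$, up to coordinate changes which are trivial modulo $p$ (Theorem~\ref{C}). The positive results hold for all smooth affine schemes with \'etale coordinates. We do not treat gluing.

We start with an integral form of Sullivan's formality criterion. We then construct an operad of tori which acts on the Hochschild complex, and use $GT$ to verify the criterion. Kontsevich's theorem is not used, and over $\Qp$ we obtain a new proof of it. The last section explains the argument in terms of weights.

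\section*{A formality criterion over $\Zp$}

Fix a prime $p$, and let $v$ be the valuation with $v(p)=1$. Fix an odd integer $\ell=2\nu+1>1$ which is a primitive root modulo $p^2$, taking $\ell=3$ if $p=2$. Put
\[ m_n=(\ell-1)(\ell^2-1)\cdots(\ell^n-1). \]
Gaussian binomial coefficients are integers, so $m_am_b$ divides $m_{a+b}$. For odd $p$ the number $v(\ell^j-1)$ is $1+v(j)$ if $p-1$ divides $j$, and $0$ otherwise. For $p=2$ it is $1$ for odd $j$ and $2+v(j)$ for even $j$. Summing over $j$ gives
\begin{equation}\label{beta}
v(m_n)\leq\beta n,\qquad\text{where}\quad
\beta=\begin{cases}p/(p-1)^2&\text{if $p$ is odd,}\\5/2&\text{if $p=2$.}\end{cases}
\end{equation}

Complexes are cohomologically graded $\Zp$-modules, and chain complexes are placed in nonpositive degrees. In a dg operad we retain only the operations of arity at least $2$.

Let $P$ be a dg operad. Let $F$ be the free $P$-algebra on a generator $\xi$ of degree $2$, completed with respect to arity. Its part of arity $n\geq2$ is the complex of coinvariants $P(n)_{\Sigma_n}$, shifted by $2n$. An element $Q=Q_2+Q_3+\cdots$ of degree $3$ determines a derivation $D_Q$ of $F$ which extends the differential of $P$ and satisfies $D_Q\xi=-Q$. We call $Q$ an \emph{equation} in $P$ if $D_Q^2=0$. A \emph{substitution} is an element $g=\xi+g_2+g_3+\cdots$ of degree $2$. Thus $Q_n$ and $g_n$ are represented by $n$-ary operations of degrees $3-2n$ and $2-2n$.

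Substitutions form a group under composition. This group acts on equations: $g_*Q$ is the equation $Q'$ determined by $D_Qg=-Q'(g)$. We write $Q\sim Q'$ for equations in the same orbit, and call them equivalent. We shall use two observations.
\begin{enumerate}[(a)]
\item In arity $n$ the condition $D_Q^2=0$ reads $dQ_n=z_n$, where $z_n$ depends only on $Q_2,\dots,Q_{n-1}$. If the condition holds in lower arities then $z_n$ is a cycle, because $D_Q$ commutes with $D_Q^2$.
\item If $g=\xi+g_n+\cdots$, then $g_*Q$ agrees with $Q$ below arity $n$, and $(g_*Q)_n=Q_n-dg_n$.
\end{enumerate}

If $V$ is a $P$-algebra and $\gamma$ is an element of degree $2$ with coefficients in a nilpotent ideal, we call $\gamma$ a \emph{solution} of $Q$ if $d\gamma+Q(\gamma)=0$. This says that $\xi\mapsto\gamma$ defines a chain map on $(F,D_Q)$. Hence $\gamma\mapsto g(\gamma)$ is a bijection from the solutions of $Q$ to those of $g_*Q$. Over $\Qp$, symmetrization identifies equations in the endomorphism operad $\End_V$ with $L_\infty$-structures on $V[1]$, and substitutions with $L_\infty$-isomorphisms whose linear part is the identity. Working with coinvariants keeps factorials out of the formulas.

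Call $P$ \emph{$\Sigma$-free} if every graded piece of $P(n)$ is a $\Sigma_n$-module induced from the trivial group. The following is an integral form of the Goldman--Millson theorem; see \cite{Ve} for a related result.

\begin{lem}\label{invariance}
Let $f\colon P\to P'$ induce quasi-isomorphisms $P(n)_{\Sigma_n}\to P'(n)_{\Sigma_n}$, and let $P'$ be $\Sigma$-free. Then $f$ is a bijection on equivalence classes of equations.
\end{lem}

\begin{proof}
Let $Q'$ be an equation in $P'$. Suppose that $Q_2,\dots,Q_{n-1}$ satisfy (a) and map to $Q'_2,\dots,Q'_{n-1}$. Then $f(z_n)=dQ'_n$. As the cone of $f$ is acyclic on coinvariants, there are $Q_n$ and $g_n$ with $dQ_n=z_n$ and $f(Q_n)=Q'_n-dg_n$. Replace $Q'$ by $(\xi+g_n)_*Q'$ and continue. This proves surjectivity.

Next we claim that for every $h\in P'(n)_{\Sigma_n}$ of degree $1-2n$, some substitution $\xi+dh+\cdots$ fixes $Q'$. Take the completed free $P'$-algebra on generators $\xi,\eta,\eta'$ of degrees $2,1,2$, with differential $D\xi=-Q'$, $D\eta=\eta'$. Let $I$ be the ideal generated by $\eta$ and $\eta'$. Its part of arity $k$, with the arity-preserving part of $D$, is $P'(k)\otimes_{\Sigma_k}W$ for a bounded acyclic complex $W$ of free $\Zp$-modules. This is acyclic because $P'$ is $\Sigma$-free.

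We solve $DY+Q'(Y)=0$ with $Y\in\xi+I$, starting from $Y=\xi+\eta'$. The error $e=DY+Q'(Y)$ lies in $I$ and has arity at least $2$. Since $Q'$ is an equation, $De$ is the derivative of $Q'$ at $Y$ in the direction $e$, which begins in higher arity than $e$. The leading term of $e$ is therefore a cycle in $I$, and we remove it by correcting $Y$ in that arity. In the resulting solution put $\eta=h$ and $\eta'=D_{Q'}h$. This gives the required substitution.

Finally suppose that $g'_*f(Q)=f(\tilde Q)$, and that $Q=\tilde Q$ and $g'=\xi$ below arity $n$. Then $Q_n-\tilde Q_n$ is a cycle with image $dg'_n$. So there are $g_n$ and $h$ with $dg_n=Q_n-\tilde Q_n$ and $f(g_n)=g'_n+dh$. Let $g=\xi+g_n$, and let $s=\xi+dh+\cdots$ fix $f(\tilde Q)$. Replacing $Q$ by $g_*Q$ and $g'$ by $s\circ g'\circ f(g)^{-1}$, we obtain the same situation for $n+1$. The composite of all the substitutions $g$ converges and takes $Q$ to $\tilde Q$.
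\end{proof}

Call a substitution $u$ in $P[1/p]$ \emph{tame} if $m_{n-1}u_n$ comes from $P$ for all $n$. Tame substitutions form a group, since $m_am_b$ divides $m_{a+b}$.

Let $H$ be a graded module with zero differential. Let $\alpha$ be the automorphism of $\End_H$ which multiplies an $n$-ary operation of degree $-e$ by $\ell^{e-n+1}$. It is conjugation by a grading automorphism of $H[1]$. It multiplies $Q_n$ by $\ell^{n-2}$ and $g_n$ by $\ell^{n-1}$.

The next criterion goes back to Sullivan \cite[Theorem 12.7]{Su}. Versions with torsion coefficients appear in \cite{CH,DH}, and denominators of associators are estimated by a similar method in \cite{APS}.

\begin{prop}\label{criterion}
Let $Q$ be an equation in $\End_H$ with $Q\sim\alpha Q$.
\begin{enumerate}[\upshape(i)]
\item $Q$ is equivalent to an equation whose $n$th term vanishes unless $n\equiv2\pmod{p-1}$.
\item There is a tame substitution $u$ with $u_*Q=Q_2$.
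\end{enumerate}
\end{prop}

\begin{proof}
Let $g_*Q=\alpha Q$. Replacing $Q$ by $u_*Q$ replaces $g$ by $\alpha(u)\circ g\circ u^{-1}$. For $u=\xi+u_n$ this adds $(\ell^{n-1}-1)u_n$ to $g_n$ and leaves the lower terms alone. So we can arrange that $g_n=0$ unless $n\equiv1\pmod{p-1}$. In the identity $D_Qg=-(\alpha Q)(g)$, every term containing $Q_k$ then has arity congruent to $k$. If $n\not\equiv2$ is minimal with $Q_n\neq0$, the identity reads $Q_n=\ell^{n-2}Q_n$ in arity $n$. But $\ell^{n-2}-1$ is a unit. This proves (i).

For (ii) we solve $u=\alpha(u)\circ g$. In arity $n$ this expresses $(1-\ell^{n-1})u_n$ as a sum of terms, each of which is integral or linear in one $u_k$ with $k<n$. By induction there is a tame solution. Then $u_*Q$ is fixed by $\alpha$, so it is quadratic.
\end{proof}

\section*{The GT-action and an operad of tori}

We write $\Ch$ for normalized chains on the nerve, with coefficients in $\Zp$. The shuffle map makes $\Ch$ of an operad in categories into a dg operad. Note that a quasi-isomorphism between chain complexes of induced $\Sigma_n$-modules is a quasi-isomorphism on coinvariants. Let $\rho$ be the automorphism of a dg operad which is multiplication by $\ell^{n-1}$ in arity $n$. It commutes with all morphisms.

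\begin{lem}\label{braids}
Suppose that $P(n)_{\Sigma_n}$ has the $\Zp$-homology of the braid group $B_n$ for all $n$. Then every cycle $Q_2$ extends to an equation in $P$, and the homology class of $Q_2$ determines this equation up to equivalence.
\end{lem}

\begin{proof}
By (a) and (b), the obstructions to existence and uniqueness lie in $H_{2n-4}(B_n,\Zp)$ and $H_{2n-3}(B_n,\Zp)$ for $n\geq3$. These groups vanish, since $B_n$ has homological dimension $n-1$ and $B_3$ is a knot group.
\end{proof}

We recall what we need about $GT$. The operad in groupoids $\PaB$ of parenthesized braids is generated by a binary object, a braiding $\tau$ and an associator, subject to the pentagon and two hexagons \cite[Theorem 6.2.4]{Fr}. Let $\widehat\PaB$ be its pro-$p$ completion. The group $\Gal(\overline\Q/\Q)$ acts on $\widehat\PaB$ through the pro-$p$ Grothendieck--Teichm\"uller group \cite{Dr,Ih}. Choose an element $\sigma$ whose $p$-adic cyclotomic character is $\ell$. It fixes all objects, composes $\tau$ with $\nu$ full twists, and composes the associator with an element of the closed commutator subgroup.

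For a pro-$p$ groupoid we let $\Ch$ mean the inverse limit of the chains on its finite quotients. Pro-$p$ completion preserves the $\Zp$-homology of pure braid groups and of finitely generated free abelian groups, see e.g.\ \cite[Section 3]{BH}. So Lemma~\ref{braids} applies to $\Ch(\widehat\PaB)$. As $\sigma$ multiplies the homology class of $\tau$ by $\ell$, we get
\begin{equation}\label{gt}
\sigma Q\sim\rho Q\qquad\text{for every equation $Q$ in $\Ch(\widehat\PaB)$.}
\end{equation}

Let $M(n)$ be the additive group of integer $n\times n$ matrices, with basis $E_{ij}$. These groups form an operad: to obtain $m\circ_im'$, repeat the $i$th row and column of $m$ once for each index of $m'$, and add $m'$ to the new diagonal block. Let $\Ord$ be the operad of total orders. Let $\cB(n)$ be the groupoid with object set $\Ord(n)$ in which every set of morphisms is $M(n)$. Then $\cB$ is an operad in groupoids, and $\cB(n)$ has the homotopy type of a torus.

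The map $h(T)=\nu\sum_{i<_Tj}E_{ji}$ is a morphism of operads $\Ord\to M$. Hence there is an endomorphism $\phi$ of $\cB$ which fixes the objects and is given by
\[ \phi(m\colon T\to T')=\ell m+h(T')-h(T). \]

We also need Berger's complete graph model $\cK$ of the little disk operad \cite{Be}, see \cite[Section 5]{MS}. An element of the poset $\cK(n)$ is a pair $\kappa=(b,T)$, where $T\in\Ord(n)$ and $b$ labels each pair $\{i,j\}$ by $0$ or $1$. We have $(b,T)\leq(b',T')$ if $b\leq b'$, with strict inequality on every pair where $T$ and $T'$ disagree. Composition substitutes one ordered labelled graph into a vertex of another. The nerve of $\cK(n)$ is equivariantly homotopy equivalent to the configuration space of $n$ points in the plane.

Define $c\colon\cK\to\cB$ by $(b,T)\mapsto T$ on objects, and on morphisms by
\[ c(\kappa\leq\kappa')=\sum_{i<_Tj,\ j<_{T'}i}E_{ji}. \]
This is a functor, because a pair is reversed at most once along a chain. It is compatible with the operad structures.

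\begin{prop}\label{tori}
For every equation $Q$ in $\Ch(\cK)$ we have $\phi\,cQ\sim\rho\,cQ$ in $\Ch(\cB)$.
\end{prop}

\begin{proof}
The map $c$ factors through the operad of fundamental groupoids $\Pi\cK$. Define $j\colon\PaB\to\Pi\cK$ by sending the binary object to $(0,12)$, the associator to an identity, and $\tau$ to the zigzag
\[ (0,12)\leq(1,21)\geq(0,21). \]
Each hexagon commutes because it lies in a subposet with a greatest element. These elements are $(b,231)$ with $b=1$ exactly on $\{1,2\},\{1,3\}$, and $(b,312)$ with $b=1$ exactly on $\{1,3\},\{2,3\}$.

The map $j$ is an equivalence in arity $2$. Configuration spaces of the plane are aspherical, so Lemma~\ref{braids} applies to $\Ch(\PaB)$ and to $\Ch(\Pi\cK)$. Thus $cQ\sim cjQ'$ for an equation $Q'$ in $\Ch(\PaB)$.

The morphism $cj$ sends $\tau$ to $E_{21}$, the full twist to $E_{12}+E_{21}$, and the associator to $0$. After pro-$p$ completion we have $cj\sigma=\phi cj$. Indeed both sides kill the associator, since $M(3)$ is abelian, and both send $\tau$ to $(\nu+1)E_{21}+\nu E_{12}$. By \eqref{gt} the desired equivalence holds in $\Ch(\widehat\cB)$, and by Lemma~\ref{invariance} it holds in $\Ch(\cB)$.
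\end{proof}

\section*{Formality of the Hochschild complex}

Let $R$ be a commutative $\Zp$-algebra and let $A$ be \'etale over $R[x_1,\dots,x_d]$, with product $\mu$. The divided powers of the partial derivatives act on $A$. Let $C$ be the complex of normalized polydifferential Hochschild cochains built from these operators. We write $c\in C^k$ as its symbol $c(y_0,\dots,y_k)$. This is a divided power polynomial, with coefficients in $A$, in the $d$-tuples $y_i-y_{i-1}$, which stand for the derivatives of the $i$th argument. It vanishes whenever $y_{i-1}=y_i$. The Hochschild differential is the alternating sum over omissions of one $y_i$.

Thus $C=A\otimes C_0$, where $C_0$ is the complex of symbols with coefficients in $\Zp$. It is the graded dual of the bar construction on a polynomial ring. Its cohomology is an exterior algebra on $d$ generators, with degree $k$ represented by symbols of order $k$. In each order, split $C_0$ into its cohomology and a contractible complex. This gives a decomposition
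\[ C=H\oplus K, \]
where $K$ is contractible and antisymmetrization identifies $H^k$ with the $k$-vector fields. By the Hochschild--Kostant--Rosenberg theorem, $C$ is quasi-isomorphic to the full Hochschild complex. Define an automorphism of $C$ by
\[ (\psi c)(y_0,\dots,y_k)=c(\ell y_0,\dots,\ell y_k). \]
It preserves $H$ and $K$, and acts on $H^k$ by $\ell^k$.

Endomorphism operads will consist of $R$-multilinear maps. Extension by zero on $K$ gives a morphism $\iota\colon\End_H\to\End_C$. Gerstenhaber's circle product defines a quadratic equation $Q^C$ in $\End_C$, with sign chosen so that $\gamma$ is a solution exactly when $\mu+\gamma$ is associative. The corresponding dg Lie algebra is the usual one.

We now let chains on the tori act on $C$. For a set $X$, let $N(X)$ be the normalized chains on the simplicial set whose $k$-simplices are $X^{k+1}$. It is a resolution of $\Zp$ if $X$ is nonempty. Consider sets $X$ with commuting automorphisms $e_1,\dots,e_n$, and let $\cN(n)$ be the complex of natural transformations
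\[ N(X)\to N(X)^{\otimes n}. \]
These complexes form an operad. To compute $\theta\circ_i\theta'$, first apply $\theta$, taking for its $i$th automorphism the product of the automorphisms belonging to $\theta'$, and then apply $\theta'$ to the $i$th factor. The group $M(n)$ acts on $\cN(n)$, with $E_{ij}$ applying $e_j$ to the $i$th factor. By naturality,
\[ (m\theta)\circ_i(m'\theta')=(m\circ_im')(\theta\circ_i\theta'). \]
Replacing each $e_j$ by $e_j^\ell$ defines an endomorphism $[\ell]$ of $\cN$, with $[\ell](m\theta)=(\ell m)[\ell]\theta$.

Evaluation on a point is a quasi-isomorphism $\cN(n)\to\Zp$. Indeed, by the Yoneda lemma $\cN(n)$ is the product totalization of the cosimplicial complex $k\mapsto N(\{0,\dots,k\}\times\Z^n)^{\otimes n}$, and each term of this is a resolution of $\Zp$.

Let $\theta\in\cN(n)$ and $a_j\otimes c_j\in A\otimes C_0$. Take $X=\Qp^d$, with $e_j$ the translation by a variable vector $z_j$. Each $c_j$ is a translation invariant cochain on $N(X)$. Pull back $c_1\otimes\dots\otimes c_n$ along $\theta$. By naturality the result is a finite linear combination of products of the $c_j$, evaluated at points of the form $y_i+\sum_j s_jz_j$ with $s_j\in\Z$. So it is a divided power polynomial in the $z_j$ and the differences of the $y_i$. Let $z_j$ act on $a_j$ by differentiation, and multiply the results in $A$.

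This defines an action of the dg operad $\cN$ on $C$. Compatibility with composition is the Leibniz rule, which says that the variable $z$ of a product is the sum of the variables of its factors. The groups $M(n)$ act trivially on the resulting operations, by translation invariance. Moreover
\begin{equation}\label{adams}
\psi\circ[\ell]\theta=\theta\circ\psi^{\otimes n},
\end{equation}
since both sides evaluate the $c_j$ at the points $\ell y_i+\ell\sum_j s_jz_j$.

Let $\cF=N(M\times\Ord)$, and let $\cE=N(\Ord)$ be the Barratt--Eccles operad. Then $\cF(n)$ is a free resolution of $\Zp$ over $M(n)\rtimes\Sigma_n$, and its quotient by $M(n)$ is $\Ch(\cB(n))$. Define a dg operad by
\[ \cG(n)=\cF(n)\otimes_{\Zp[M(n)]}\cN(n). \]
It comes with morphisms
\[ \Ch(\cB)\longleftarrow\cG\longrightarrow\cE\otimes\End_C\longrightarrow\End_C, \]
and the left one is a quasi-isomorphism on coinvariants, by freeness of $\cF(n)$. Let $\Phi$ be the endomorphism of $\cG$ which is $(m,T)\mapsto(\ell m+h(T),T)$ on $\cF$ and $[\ell]$ on $\cN$. On the left it covers $\phi$. On the right it covers $\theta\mapsto\psi^{-1}\theta\psi^{\otimes n}$, by \eqref{adams}.

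\begin{prop}\label{lift}
There is an equation in $\cG$ whose image in $\End_C$ is $Q^C$ and whose image in $\Ch(\cB)$ comes from $\Ch(\cK)$.
\end{prop}

\begin{proof}
We use the sequence operad of \cite{MS,BF}. In arity $n$ it is spanned by the words $f=f_1\cdots f_r$ in the letters $1,\dots,n$ which contain every letter and have no equal adjacent letters. Such a word has chain degree $r-n$. It acts on $N(X)$ by the $r$-fold Alexander--Whitney coproduct, followed by concatenation of the simplices in the positions which carry the same letter.

For $\kappa=(b,T)\in\cK(n)$, let $\cS(\kappa)$ be spanned by the words with the following property: if $i<_Tj$ then there is no subsequence $jij$, and if moreover $b_{ij}=0$ then there is no subsequence $ji$. By \cite[Section 5]{MS}, the $\cS(\kappa)$ are resolutions of $\Zp$, they increase with $\kappa$, and $\cS(\kappa)\circ_i\cS(\kappa')\subset\cS(\kappa\circ_i\kappa')$. A word without subsequences $ijij$ has length at most $2n-1$, so $\cS(\kappa)$ vanishes above chain degree $n-1$.

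For $f\in\cS(b,T)$ define $\langle f\rangle_T\in\cN(n)$ as follows. Between the coproduct and the concatenation, apply to the $t$th factor the product of those $e_j$ for which $j>_Tf_t$ and $j$ occurs to the left of position $t$. We claim that
\begin{equation}\label{words}
\begin{gathered}
d\langle f\rangle_T=\langle df\rangle_T,\qquad
\langle f\rangle_T\circ_i\langle f'\rangle_{T'}=\langle f\circ_if'\rangle_{T\circ_iT'},\\
\langle f\rangle_{T'}=c(\kappa\leq\kappa')\,\langle f\rangle_T\quad\text{if $f\in\cS(\kappa)$ and $\kappa\leq\kappa'=(b',T')$.}
\end{gathered}
\end{equation}

Recall that $df$ is a signed sum over deletions of one occurrence of a repeated letter. The composite $f\circ_if'$ is a signed sum over the ways of cutting $f'$ into overlapping pieces and inserting these at the occurrences of $i$. Both formulas follow from (co)associativity and the identities
\[ d(*)=\epsilon\otimes1-1\otimes\epsilon,\qquad
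\Delta\circ *=(1\otimes*)(\Delta\otimes1)+(*\otimes1)(1\otimes\Delta) \]
for the coproduct $\Delta$, its counit $\epsilon$ and the signed concatenation $*$, cf.\ \cite{Me}. The further relation $*\circ\Delta=0$ serves only to discard words with equal adjacent letters, and these do not arise from words without subsequences $ijij$. Since $\Delta$, $\epsilon$ and $*$ commute with automorphisms of $X$, both formulas remain true with automorphisms inserted. Each position keeps its automorphism, and in a composite an inserted position receives the product of those from $f$ and $f'$.

If $j>_Tf_t$, all occurrences of $j$ lie on the same side of position $t$. Hence the automorphism prescribed at $t$ is unaffected by deleting an occurrence of a repeated letter. For the same reason, if $i>_Tf_t$ then in $f\circ_if'$ either all letters of $f'$ or none of them lie to the left of that position. An inserted position has to its left the larger outer letters which were to its left in $f$, and the larger inner letters which were to its left in $f'$. This proves the first line of \eqref{words}. For the second, let $i<_Tj$ and $j<_{T'}i$. Then $b_{ij}=0$, so every $i$ precedes every $j$ in $f$. Passing from $T$ to $T'$ therefore applies $e_i$ at every occurrence of $j$, which is the action of $E_{ji}$.

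Now form the homotopy colimit
\[ \cH(n)=\bigoplus_{\kappa_0<\dots<\kappa_q}[\kappa_0,\dots,\kappa_q]\otimes\cS(\kappa_0). \]
The shuffle map makes $\cH$ a $\Sigma$-free dg operad, and $\cH\to\Ch(\cK)$ is a quasi-isomorphism. Write $\kappa_j=(b_j,T_j)$. By \eqref{words} the formula
\[ [\kappa_0,\dots,\kappa_q]\otimes f\longmapsto\big(c(\kappa_0\leq\kappa_j),T_j\big)_{0\leq j\leq q}\otimes\langle f\rangle_{T_0} \]
defines a morphism of dg operads $\cH\to\cG$ lying over $c$. The second line of \eqref{words} gives compatibility with the face which omits $\kappa_0$.

The composite $\cH\to\End_C$ kills the summands with $q>0$. So it vanishes in chain degree $2n-3$ for $n\geq3$. In arity $2$, with $\kappa=(1,12)$, there is a cycle in the coinvariants of the form
\[ [\kappa]\otimes121\ \pm\ \big([(0,12),\kappa]\otimes12-[(0,21),\kappa]\otimes21\big). \]
By Lemma~\ref{braids} it extends to an equation in $\cH$, whose image in $\End_C$ is the single operation $\langle121\rangle_{12}$. This is Steenrod's $\cup_1$-product, with the arguments of the first cochain to the right of the inserted one shifted by $z_2$. In other words it is Gerstenhaber's circle product. Choosing the sign of the cycle appropriately, we obtain $Q^C$.
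\end{proof}

We can now prove the formality theorem. For a bivector field $\pi$, with bracket $\{-,-\}$, let $J(\pi)$ be the trivector field $\{\{a,b\},c\}+\{\{b,c\},a\}+\{\{c,a\},b\}$.

\begin{thm}\label{A}
There is an equation $Q$ on the polyvector fields $H$ such that:
\begin{enumerate}[\upshape(i)]
\item $\iota Q$ is equivalent to the associativity equation $Q^C$;
\item $Q_2$ induces the Schouten bracket, and $Q_2(\pi)=\pm J(\pi)$ for $\pi\in H^2$;
\item $Q_n=0$ unless $n\equiv2\pmod{p-1}$;
\item a tame substitution takes $Q$ to $Q_2$.
\end{enumerate}
In particular the dg Lie algebra $C[1]$ becomes formal after inverting $p$, by an $L_\infty$-quasi-isomorphism whose $n$th component has denominator dividing $m_{n-1}$.
\end{thm}

\begin{proof}
Let $Q^\cG$ be the equation of Proposition~\ref{lift}. Proposition~\ref{tori} and Lemma~\ref{invariance} give $\Phi Q^\cG\sim\rho Q^\cG$. So for its image in $\cE\otimes\End_C$, conjugating by $\psi$ and applying $\rho$ give equivalent equations.

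The map $\iota$ is a homotopy equivalence in each arity and commutes with conjugation by $\psi$. Hence Lemma~\ref{invariance} applies to $\cE\otimes\End_H\to\cE\otimes\End_C$. Up to equivalence our equation comes from $\cE\otimes\End_H$, and it has the same property there. Let $Q$ be its image in $\End_H$. Then (i) holds.

On $\End_H$, conjugation by $\psi$ multiplies an operation of degree $-e$ by $\ell^e$, so it equals $\rho\alpha$. Thus $\alpha Q\sim Q$. After replacing $Q$ by an equivalent equation, Proposition~\ref{criterion} gives (iii) and (iv).

By (b), the element $Q_2(\pi)$ is the cohomology class of $Q^C(\pi)$, and the bracket defined by $Q_2$ is the one induced by the Gerstenhaber bracket. The antisymmetrization of the associator of a bilinear map is the Jacobi expression of its commutator. This proves (ii).
\end{proof}

\section*{Quantization at a prime}

We first recall why nothing is lost by using polydifferential cochains. Suppose that $R$ is a complete discrete valuation ring, that $\hbar\neq0$ lies in its maximal ideal, and that $2\leq N\leq\infty$. A subscript $N$ denotes reduction modulo $\hbar^N$, or completion if $N=\infty$. A \emph{lifting} is a flat and complete associative $R_N$-algebra $B$ with an isomorphism $B/\hbar\cong A/\hbar$. Isomorphisms of liftings must respect this identification.

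\begin{lem}\label{differential}
Every lifting is isomorphic to $(A_N,\mu+\gamma)$ for some $\gamma\in\hbar C^2_N$. Every isomorphism between two such liftings lies in $1+\hbar C^1_N$.
\end{lem}

\begin{proof}
The module $A/\hbar$ is flat over an Artin local ring, hence free. Lifting a basis identifies $B$ with $A_N$ as a module. Suppose that the product is $\mu+\gamma+\hbar^j\delta$, where $\gamma\in\hbar C_N^2$ and $1\leq j<N$. Associativity shows that $d\delta$ lies in $C$ modulo $\hbar$. Now $C/\hbar$ is quasi-isomorphic to the full Hochschild complex of $A/\hbar$. So modulo $\hbar$ the cochain $\delta$ is an element of $C$ plus a coboundary $d\eta$. We remove the coboundary by the linear automorphism $1\pm\hbar^j\eta$, and proceed by induction on $j$.

For an isomorphism the same induction applies in degree $1$. There are no coboundaries in that degree, since $A/\hbar$ is commutative.
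\end{proof}

A \emph{Poisson bracket} is a bivector field with $J(\pi)=0$. A \emph{quantization} of it modulo $\hbar^N$, where $\hbar$ is now an indeterminate, is a flat associative deformation of $A$ over $R[\hbar]/\hbar^N$ whose commutator is $\hbar\{-,-\}$ modulo $\hbar^2$.

\begin{thm}\label{B}
Over any $\Zp$-algebra $R$, every Poisson bracket on $A$ has a quantization modulo $\hbar^{p+1}$. Over any field $\mathbf k$ of characteristic $p$, the Poisson bracket on $\mathbf k[x_1,\dots,x_4]$ given by
\[ \{x_1,x_2\}=x_1x_2,\qquad\{x_3,x_4\}=x_1^p\,x_3x_4, \]
with all other pairs of variables commuting, has no quantization modulo $\hbar^{p+2}$.
\end{thm}

\begin{proof}
By parts (ii) and (iii) of Theorem~\ref{A}, if $\pi$ is Poisson then $\hbar\pi$ solves $Q$ modulo $\hbar^{p+1}$. Part (i) turns it into a solution of $Q^C$ with the same first order term. This proves the first assertion.

For the second, fix $Q$ for $A=\Zp[x_1,\dots,x_4]$, and let $\pi$ be the bivector field over $\Zp$ given by the displayed formulas. It is Poisson modulo $p$, where $x_1^p$ is killed by all derivations. Let $S$ be one of the two rings
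\[ \mathbf k[\hbar]/\hbar^{p+2}\qquad\text{or}\qquad\Zp[\zeta]/\hbar^{p+2}. \]
In the second, $\zeta$ is a primitive $p$th root of unity and $\hbar=\zeta-1$. Suppose that there is a lifting over $S$ whose commutator is $\hbar\pi$ modulo $\hbar^2$. By Lemma~\ref{differential} and Theorem~\ref{A}, there is a bivector field $\pi'\equiv\pi\pmod\hbar$ over $S$ such that
\begin{equation}\label{obstruction}
0=Q(\hbar\pi')=\pm\hbar^2J(\pi')+\hbar^{p+1}Q_{p+1}(\pi).
\end{equation}

Invert the variables and put $\theta_i=dx_i/x_i$. Then $\pi$ and $\pi'$ become nondegenerate. The inverse of $\pi'$ is a $2$-form $\omega$ with
\[ \omega\equiv\pm(\theta_1\theta_2+x_1^{-p}\theta_3\theta_4)\pmod\hbar. \]
Use $\omega$ to identify trivector fields with $3$-forms. Then $J(\pi')$ becomes $\pm d\omega$. Let $a\in S^\times$ be the coefficient of $x_1^{-p}\theta_3\theta_4$ in $\omega$. The coefficient of $x_1^{-p}\theta_1\theta_3\theta_4$ in $d\omega$ is $-pa$. Taking this coefficient in \eqref{obstruction}, we find
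\begin{equation}\label{coefficient}
p\,a\,\hbar^2=b\,\hbar^{p+1}.
\end{equation}
Here $b\in\Zp$ depends only on $Q$ and $\pi$, and not on $S$ or the lifting, because the last term of \eqref{obstruction} involves $\omega$ only modulo $\hbar$.

Over $\Zp[\zeta]$ such a lifting exists. It is the algebra with relations
\[ x_1x_2=\zeta x_2x_1,\qquad x_3x_4=(1+\hbar x_1^p)\,x_4x_3, \]
in which the other pairs of variables commute. Since $x_1\mapsto\zeta^{-1}x_1$ fixes $x_1^p$, this is an iterated skew polynomial ring, and it is free on the ordered monomials. As $p\hbar^2\neq0$ in $\Zp[\zeta]/\hbar^{p+2}$, equation \eqref{coefficient} shows that $b$ is a unit. But then \eqref{coefficient} cannot hold in $\mathbf k[\hbar]/\hbar^{p+2}$, where its left side is zero.
\end{proof}

In mixed characteristic we can also use part (iv) of Theorem~\ref{A}. Let $R$ be a complete discrete valuation ring of characteristic $0$ and residue characteristic $p$. Write a hat for $p$-adic completion.

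\begin{thm}\label{C}
Let $0\neq\hbar\in R$ satisfy $v(\hbar)>\beta+\frac1{p-1}$. There is a bijection between
\begin{enumerate}[\upshape(i)]
\item isomorphism classes of liftings of $A/\hbar$ to a flat and complete associative $R$-algebra, and
\item Poisson brackets on $\widehat A$, modulo the $R$-algebra automorphisms of $\widehat A$ which are the identity modulo $\hbar$.
\end{enumerate}
Under this bijection $\hbar^{-1}[a,b]\equiv\{a,b\}$ modulo the maximal ideal of $R$. One may take $\hbar=p$ for $p\geq5$, $\hbar=9$ for $p=3$, and $\hbar=16$ for $p=2$.
\end{thm}

\begin{proof}
Let $L'=\widehat C[1]$ be the Hochschild dg Lie algebra. Let $L$ be the product of the Schouten algebra $\widehat H[1]$ and the abelian dg Lie algebra $\widehat K[1]$. Theorem~\ref{A} gives an $L_\infty$-isomorphism $U$ from $L[1/p]$ to $L'[1/p]$ whose linear part is the identity. By \eqref{beta}, the $n$th components of $U$ and of its inverse lower valuations by at most $(n-1)\beta$.

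Put $\delta=v(\hbar)-\beta$. Then $\delta>\frac1{p-1}$, while $v(n!)\leq\frac{n-1}{p-1}$ for $n\geq1$. So $\gamma\mapsto\sum_n\frac1{n!}U_n(\gamma,\dots,\gamma)$ converges on $\hbar L^1$, and its nonlinear terms have valuation greater than $v(\hbar)$. It is a bijection between the Maurer--Cartan elements divisible by $\hbar$ in $L$ and in $L'$. It remains to compare the equivalence relations.

Call a series $\sum_ja_jt^j/j!$ \emph{small} if $v(a_j)\geq v(\hbar)+j\delta$ for all $j\geq0$. A \emph{path} in $L$ or $L'$ is a Maurer--Cartan element $\gamma(t)=\sum_j\gamma_jt^j/j!$, with $\gamma_0$ divisible by $\hbar$, together with a series $\lambda(t)$ of degree $0$, such that $\dot\gamma$ and $\lambda$ are small and
\[ \dot\gamma=[\lambda,\gamma]-d\lambda. \]
The coefficients $\gamma_j/j!$ are divisible by $\hbar$ and tend to zero, so a path has endpoints $\gamma(0)$ and $\gamma(1)$.

We claim that $U$ takes paths to paths, and respects endpoints. The usual formulas for the action of an $L_\infty$-morphism converge and preserve the equations. They express the new $\dot\gamma$ and $\lambda$ as $\sum_n\frac1{n!}U_{n+1}(\gamma,\dots,\gamma,a)$, with $a=\dot\gamma$ or $a=\lambda$. The $j$th derivative of this series at $t=0$ is an integral combination of terms
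\[ \tfrac1{n!}\,U_{n+k+1}(\gamma_0,\dots,\gamma_0,\gamma_{j_1},\dots,\gamma_{j_k},a_{j_0}), \]
where $j_1,\dots,j_k\geq1$ and $j_0+\dots+j_k=j$. Such a term has valuation at least $n(\delta-\frac1{p-1})+v(\hbar)+j\delta$. This proves the claim, and the same argument applies to $U^{-1}$. Hence $U$ is a bijection on Maurer--Cartan elements modulo paths.

In the contractible complex $\widehat K[1]$, every such element is joined to $0$ by a linear path. In $\widehat H[1]$ and in $L'$, the elements of degree $0$ are operators on $\widehat A$. Given a path, solve $\dot\varphi=\lambda\varphi$ with $\varphi(0)=1$. The recursion $\varphi_{j+1}=\sum_i\binom ji\lambda_i\varphi_{j-i}$ shows that $\dot\varphi$ is small. So $\varphi(1)$ exists and is the identity modulo $\hbar$. In $L'$ it is an isomorphism from $\mu+\gamma(0)$ to $\mu+\gamma(1)$. In $\widehat H[1]$ it is an algebra automorphism taking the bracket $\gamma(0)$ to $\gamma(1)$.

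Conversely, let $\varphi$ be an isomorphism of either kind. Then $\lambda=\log\varphi$ converges and is divisible by $\hbar$. It lies in $\widehat C^1$ in the first case, by Lemma~\ref{differential}, and is a derivation in the second. Transporting $\gamma_0$ by $e^{t\lambda}$ gives $v(\gamma_j)\geq jv(\hbar)$, so it is a path.

By Lemma~\ref{differential} the classes in $L'$ therefore form the set (i). After division by $\hbar$, the classes in $L$ form the set (ii).
\end{proof}

\begin{rem}
A tame substitution already converges when $v(\hbar)>\beta$, and this suffices to match solutions with solutions. Hence for every odd $p$, a bracket on $\Fp[x_1,\dots,x_d]$ arises as $p^{-1}[a,b]$ in an associative lifting to $\Zp$ if and only if it lifts to a Poisson bracket on the completion of $\Zp[x_1,\dots,x_d]$.

Some lower bound on $v(\hbar)$ is necessary. The completion of the skew polynomial ring in the proof of Theorem~\ref{B} is a lifting with $v(\hbar)=\frac1{p-1}$. Its bracket has no Poisson lifting to $\Zp[\zeta]$, since we saw that $d\omega$ has the nonzero coefficient $-pa$. We do not know whether Theorem~\ref{C} holds whenever $v(\hbar)>\frac1{p-1}$.
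\end{rem}

\section*{Remarks on weights and quantization}

The quantum torus $x_1x_2=qx_2x_1$ shows what to expect. Its parameter lies in the multiplicative group, whereas the Poisson brackets $\{x_1,x_2\}=ax_1x_2$ form an additive group. In characteristic zero the two are identified by $q=e^a$. The exponential has its first denominator divisible by $p$ in degree $p$, and it converges for $v(a)>\frac1{p-1}$. It can also be characterized as the coordinate which linearizes the map $q\mapsto q^\ell$, and that map is defined integrally. The equivalence $\alpha Q\sim Q$ plays the role of $q\mapsto q^\ell$ for arbitrary deformations, and the tame substitution of Theorem~\ref{A} plays the role of the logarithm.

In the language of \cite{Pe}, a $k$-vector field has weight $k-1$, meaning that it transforms by this power of the cyclotomic character. The term $Q_n$ takes $n$ bivector fields, of total weight $n$, to a trivector field, of weight $2$. In characteristic zero this rules out every $n>2$. Modulo $p$ the cyclotomic character has order $p-1$, so the first term it allows is $Q_{p+1}$. Theorem~\ref{B} says that this term does occur.

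That Galois symmetries should act on quantizations was proposed by Kontsevich \cite{K99}. In characteristic zero the action of $GT$ on formality morphisms is well understood \cite{Wi15,Do}, and Banks, Panzer and Pym \cite{BPP} proved an integrality theorem for the weights of the logarithmic formality morphism in terms of multiple zeta values. The homology of $\cB$ is an operad of directed graphs, and in characteristic zero the passage from brace operations to the action of graphs on polyvector fields is due to Willwacher \cite{Wi16}. In the argument above the tori act on the cochains from the start, over the integers, and formality is deduced afterwards.

\begin{rem}
The action of $\cG$ depends on the commuting vector fields $\partial/\partial x_i$. To extend the theorems to all smooth schemes one would have to compare different systems of \'etale coordinates, which we have not done. In characteristic zero this step brings in characteristic classes \cite{K99}, and one should expect the same over $\Zp$.
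\end{rem}

\end{document}
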